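\documentclass[a4paper,12pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\e}{\varepsilon}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\uapp}{u^{\varepsilon}_{\mathrm{app}}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{mydef}{Definition}[section]
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{lem}[mydef]{Lemma}
\newtheorem{prop}[mydef]{Proposition}
\newtheorem{rk}[mydef]{Remark}

\title{Dispersive shocks in the zero-dispersion limit for the Calogero-Moser derivative NLS equation}
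\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the solutions of the Calogero-Moser derivative NLS equation with small dispersion $\e$, on the line and on the torus, for smooth WKB initial data and beyond the breaking time. We express the solution through a generalized eigenfunction, reduce the eigenvalue equation to first order differential equations, and obtain a finite Evans matrix by stationary phase. In the defocusing case, the solution is an explicit modulated multi-phase wave up to an error $O(\e)$, away from caustics and vacuum. In the focusing case, we prove existence and the same expansion when the amplitude does not vanish and the initial velocity has not broken. An example shows that blow-up can occur without the last assumption.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the limit $\e\to0$ for the Calogero-Moser derivative nonlinear Schr\"odinger equation
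\begin{equation}\tag{CM-$\e$}\label{eq:cm}
i\partial_tu+\e\partial_x^2u=2\sigma\, u\,D\Pi(|u|^2),\qquad x\in\K,
\end{equation}
where $\K$ is $\R$ or $\T=\R/2\pi\Z$. Here $0<\e\le1$, $D=-i\partial_x$, and $\Pi$ is the Szeg\H{o} projector onto nonnegative frequencies.

The defocusing equation ($\sigma=1$) governs envelopes of internal waves in a deep fluid~\cite{Pel}. The focusing equation ($\sigma=-1$) arises as a continuum limit of the Calogero-Moser particle system~\cite{ABW,GL}. If $u=\sqrt\rho\,e^{iS/\e}$, then formally, as $\e\to0$, both $\partial_xS$ and $\partial_xS+\sigma\rho$ solve the Burgers equation $\partial_tv+2v\partial_xv=0$. Once one of them breaks, Whitham's modulation theory predicts oscillations of amplitude of order one and wavelength of order $\e$, see Matsuno~\cite{Mat03}. To our knowledge, these oscillations have not been described rigorously for any class of initial data.

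\subsection{Zero-dispersion limit for WKB initial data}

Our purpose is to compute the oscillations, including their phase, without assuming that the data are rational, analytic, bell shaped or in the Hardy space. We write $C_b^\infty$ for the space of smooth functions on $\R$ which are bounded together with all their derivatives.

\begin{mydef}[WKB initial data]
We consider $u_0^\e=ae^{iS/\e}$, where $a$ is complex valued, $S$ is real valued, and both are independent of $\e$. If $\K=\R$, we assume that $a\in H^\infty(\R)$ and $S'\in C_b^\infty$. If $\K=\T$, we assume that $a$ and $S$ are smooth and $2\pi$-periodic. We denote by $u^\e$ the maximal smooth solution of~\eqref{eq:cm} with this initial data, and by $T^\e$ its lifespan.
\end{mydef}

The Cauchy theory is recalled in Appendix~\ref{app:lax}. In the defocusing case $T^\e=+\infty$, see Remark~\ref{rk:global}. For $t>0$ and $x\in\R$, we define functions of $y\in\R$ by
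\[
v_-=S',\qquad v_+=S'+\sigma|a|^2,\qquad b_\pm(y)=v_\pm(y)+\frac{y-x}{2t},
\]
\[
h_-(y)=S(y)+\frac{(y-x)^2}{4t},\qquad h_+(y)=h_-(y)+\sigma\int_0^y|a|^2,
\]
so that $h_\pm'=b_\pm$. We call the zeroes of $b_\pm$ \emph{stationary points}. At such a point $y$, the number $(x-y)/2t$ is a branch at $(t,x)$ of the multivalued Burgers solution with initial data $v_\pm$.

\begin{mydef}[Regular points and bands]
The point $(t,x)$ is regular if all the zeroes of $b_+b_-$ are simple. In this case $b_\pm$ has an odd number $n_\pm$ of zeroes, and we set $2N=n_++n_-$. The bands are the connected components of $\{b_+<0\}$ and those of $\{b_->0\}$. There are two unbounded bands $(-\infty,y_0)$ and $(y_N,+\infty)$, and $N-1$ bounded bands $(y_j',y_j'')$, $1\le j\le N-1$.
\end{mydef}

Thus we exclude the caustics of the two Burgers solutions, and the characteristics issued from the zeroes of $a$. At a regular point, let $W_\pm$ be the monic polynomial of degree $n_\pm$ with the same zeroes as $b_\pm$, and let $W=W_+W_-$. We set
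\begin{equation}\label{eq:q}
d=\frac{n_--n_+}{2},\qquad \ell=\log\Big(\frac{b_+W_-}{b_-W_+}(1+y^2)^{-d}\Big),\qquad q=(y+i)^de^{\Pi\ell}.
\end{equation}
The function $\ell$ is real and smooth, and it is $O(1/|y|)$ together with all its derivatives. Hence $\ell\in H^\infty(\R)$, even when $\K=\T$.

\begin{mydef}[Evans matrix and multi-phase profile]\label{def:A}
At a zero $y$ of $b_\pm$, let
\[
\Theta(y)=\frac{h_\pm(y)}{\e}+\frac\pi4\sgn b_\pm'(y)+\arg a(y)-\arg q(y),\qquad \kappa(y)=\frac{e^{i\Theta(y)}}{\sqrt{|W'(y)|}}.
\]
Let $A=A(t,x;\e)$ be the $N\times N$ matrix with coefficients
\[
A_{j,l}=\kappa(y_j')(y_j')^{l-1}+\kappa(y_j'')(y_j'')^{l-1}\quad(j\le N-1),\qquad A_{N,l}=\kappa(y_N)y_N^{l-1}.
\]
Let $A'$ be obtained by deleting the last row and the last column of $A$, with $\det A'=1$ if $N=1$. When $\det A\ne0$, we define
\[
\uapp(t,x)=\frac{e^{-i\pi/4}}{\sqrt{2t}}\;\overline{\Big(\frac{\det A'}{\det A}\Big)}.
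\]
\end{mydef}

For $N=1$ this is a WKB wave. In general it is a wave with $N-1$ additional fast phases $\Theta(y_j'')-\Theta(y_j')$, whose wave numbers are differences of Burgers branches. For instance, let $\sigma=1$ and $N=2$, and denote the four branches by $\lambda_1>\lambda_2>\lambda_3>\lambda_4$. Then
\[
|\uapp|^2=\lambda_1-\lambda_4-\frac{(\lambda_2-\lambda_3)(1-r^2)}{1+r^2+2r\cos\theta},\qquad r^2=\frac{(\lambda_1-\lambda_2)(\lambda_3-\lambda_4)}{(\lambda_1-\lambda_3)(\lambda_2-\lambda_4)},
\]
with $\theta=\Theta(y_1'')-\Theta(y_1')$. Exact multi-phase solutions were constructed in~\cite{Mat00,ABW,Mat23}. We can now state the main theorem.

\begin{thm}[Strong zero-dispersion asymptotics]\label{thm:main}
Let $K$ be a compact set of regular points. There exist $C,\e_0>0$ such that the following holds for $\e<\e_0$ and $(t,x)\in K$ with $t<T^\e$.
\begin{enumerate}
\item If $|\det A|\ge C\e$, then $|u^\e(t,x)-\uapp(t,x)|\le C\e|\det A|^{-2}$.
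\item If $\sigma=1$, or if $\sigma=-1$ and $\min(n_+,n_-)=1$, then $|\det A|\ge1/C$ and
\[
|u^\e(t,x)-\uapp(t,x)|\le C\e.
\]
\end{enumerate}
\end{thm}

The next statement holds across the caustics and needs no lower bound on $\det A$.

\begin{thm}[Limit of the density and convergence in norm]\label{thm:density}
Fix $t>0$, and let $\e\to0$ through values such that $t<T^\e$.
\begin{enumerate}
\item In the sense of Radon measures in $x$,
\[
|u^\e(t,x)|^2\rightharpoonup\frac1{2t}\Leb\{y\in\R\mid b_+(y)b_-(y)<0\}.
\]
\item Assume that $a\ne0$ almost everywhere. Then $u^\e(t)-\uapp(t)\to0$ in measure on bounded intervals. If $\sigma=1$, the convergence holds in $L^2_{\mathrm{loc}}$.
\end{enumerate}
\end{thm}

At a regular point, the limit in point 1 is the alternating sum of the $2N$ Burgers branches.

\paragraph{Zero-dispersion limit for the Calogero-Moser equation}
The closest earlier result is due to Badreddine~\cite{Bad}. It concerns data in the Hardy space of the line with $S=0$, and identifies the weak $L^2$ limit of $u^\e$. The modulus of this limit is an alternating product over the branches, and its phase is the Hilbert transform of a logarithm, like $\arg q$. A weak limit averages out the oscillations and does not determine the limit of $|u^\e|^2$. When $S=0$ we have $n_-=1$, so point 2 of Theorem~\ref{thm:main} applies with both signs.

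\paragraph{Explicit formulas}
The proof in~\cite{Bad} uses the explicit formula of Killip, Laurens and Vi\c{s}an~\cite{KLV}, which is modeled on G\'erard's formula for the Benjamin-Ono equation~\cite{Ger}. It requires data in the Hardy space, which WKB data usually are not. The lack of a formula outside this space is pointed out by Chapouto, Forlano and Laurens in~\cite{CFL2}. We derive the one we need from a Lax pair on the full space $L^2$, for which we refer to~\cite{CFL1,CFL2} and the references therein.

\paragraph{Comparison with the Benjamin-Ono and cubic NLS equations}
For the Benjamin-Ono equation on the line with rational data, strong multi-phase asymptotics were proved by Blackstone, Gassot, G\'erard and Miller~\cite{BGGM}. Their theorem is the model for Theorem~\ref{thm:main}. For the defocusing cubic NLS equation, the semiclassical limit was obtained before breaking by Grenier~\cite{Gre}, and in the weak sense after breaking by Jin, Levermore and McLaughlin~\cite{JLM}. Strong asymptotics for focusing soliton ensembles built from analytic data are given in~\cite{KMM}.

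\subsection{Lifespan in the focusing case}

After rescaling to $\e=1$, the mass of the data is $\|a\|_{L^2}^2/\e$. The global theory for small mass~\cite{GL,KLV} is therefore not available, and smooth solutions of large mass can blow up~\cite{KKK,CL}. The condition $t<T^\e$ has to be examined.

\begin{thm}[Lifespan]\label{thm:life}
Let $\sigma=-1$.
\begin{enumerate}
\item Let $T>0$. Assume that $a$ does not vanish and that $\inf(1+2TS'')>0$. Then $T^\e>T$ for all small $\e$. In particular, if $S=0$ and $a$ does not vanish, then $T^\e\to+\infty$ as $\e\to0$.
\item There exist WKB data on $\R$, with $a$ a positive Schwartz function, and a sequence $\e_n\to0$ such that $T^{\e_n}\le1/2$.
\end{enumerate}
\end{thm}

Under the assumptions of point 1, we have $n_-=1$ for $t\le T$, while $v_+$ may break any number of times. The $O(\e)$ estimate of Theorem~\ref{thm:main} then holds up to time $T$ with no further condition. For other focusing data, our results apply up to $T^\e$, which we do not determine. We also do not describe the transition layers around the caustics.

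\subsection{Strategy of proof}

The main idea comes from Gassot's study of the Benjamin-Ono Lax operator on the torus~\cite{Gas}, which builds on work of Miller and Wetzel on the line~\cite{MW}. For a trigonometric polynomial potential, the eigenvalue equation is there turned into a first order differential equation whose source term has finitely many unknown coefficients. The solution lies in the Hardy space only if certain oscillatory integrals of the source vanish. This gives an Evans determinant, which is expanded into Vandermonde determinants by steepest descent.

We apply this scheme to the operator $y+2tL-x$, where $L$ is the Lax operator of $u_0^\e$. The value $u^\e(t,x)$ is an integral of a generalized eigenfunction $\psi$, and the positive and negative frequency parts of $\psi$ solve
\[
(\e D+b_\pm)\psi_\pm=s_\pm.
\]
The frequency constraint forces the integral of $e^{ih_\pm/\e}s_\pm$ over a neighborhood of each bounded band to be negligible.

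We cannot approximate $a$ and $S$ by trigonometric polynomials, because the oscillations are sensitive to perturbations of size $\e$. The sources $s_\pm$ thus range in an infinite dimensional space. However, all their derivatives are controlled by an arbitrarily weak norm of $\psi$. A Wiener-Hopf factorization then determines them, up to $O(\e)$, in terms of one polynomial of degree $N-1$. The factor $q$ plays the role of the complex stationary points in~\cite{Gas}, and no contour has to be deformed. The resulting conditions on the polynomial are of the type used by Dobrokhotov and Krichever~\cite{DK} to construct multi-phase waves.

\paragraph{Plan of the paper}
Section~\ref{sec:eig} contains the representation formula and the reduction to differential equations. The Evans matrix is derived in Section~\ref{sec:evans}. Theorems~\ref{thm:main} and~\ref{thm:density} are proved in Section~\ref{sec:zero}, and Theorem~\ref{thm:life} in Section~\ref{sec:life}. The appendices deal with the Lax pair and with two elementary estimates.

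\section{Eigenvalue equation for WKB data}\label{sec:eig}

From now on, operators and Sobolev spaces are taken on the line, and periodic functions are viewed as elements of $C_b^\infty$. We write $\langle f,g\rangle=\int_\R f\bar g$, $\jy=(1+y^2)^{1/2}$, $\Pi_+=\Pi$ and $\Pi_-=1-\Pi$. We also set
\[
X^m=\jy^{-1}H^{-m},\qquad \Sigma=\jy^{-1}H^\infty,\qquad |s|_j=\|s\|_{L^\infty}+\|s'\|_{H^j}.
\]
For $g\in C_b^\infty$, the form $f\mapsto\int fg$ is continuous on $X^m$.

We use two standard facts. First,
\begin{equation}\label{eq:comm}
[\Pi,g]:H^{-m}\to H^j\ \text{ is bounded for all }m,j,\ \text{ if }g\in C_b^\infty.
\end{equation}
Indeed, $\Pi$ is the sum of a compactly supported bounded multiplier and of a smooth multiplier which is locally constant outside $[-1,1]$, and the pseudodifferential calculus applies to the latter. Second, on the Fourier side we see that
\begin{equation}\label{eq:comm-y}
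[y,\Pi]f=\frac{i}{2\pi}\int_\R f,\qquad f\in X^m.
\end{equation}

\subsection{Eigenfunctions and representation formula}

\begin{mydef}[Eigenfunctions]
An eigenfunction at $(t,x)$ is a solution $\psi\in H^{-1}$ of
\begin{equation}\label{eq:eig}
\Lc_\e\psi:=\e D\psi+b_-\psi+\sigma a\Pi(\bar a\psi)=0.
\end{equation}
We write $\psi_\pm=\Pi_\pm\psi$ and $g_\pm=\Pi_\pm(\bar a\psi)$.
\end{mydef}

We will see that eigenfunctions are smooth and bounded, and that the limit
\[
\alpha(\psi)=\lim_{y\to+\infty}e^{ih_-(y)/\e}\psi(y)
\]
exists.

\begin{thm}[Representation formula]\label{thm:rep}
For $0<t<T^\e$ and $x\in\R$, there is an eigenfunction $\psi$ at $(t,x)$ such that
\[
\alpha(\psi)=\frac{e^{i\pi/4}}{\sqrt{4\pi\e t}},\qquad \overline{u^\e(t,x)}=\int_\R\bar a\psi.
\]
\end{thm}

\subsection{Reduction to differential equations}\label{part:ode}

In this part $(t,x)$ lies in a compact subset of $(0,\infty)\times\R$ and need not be regular. The constants are independent of $\e$, and depend on $a$ and $S'$ only through their bounds in $C_b^\infty$. By translation, the estimates also hold uniformly in $x\in\R$ if the weights are centered at $x$.

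Set $R_\pm=b_\pm\Pi_\pm-\Pi_\pm\Lc_0$, that is,
\[
R_+=[b_-,\Pi]+\sigma\big(|a|^2\Pi-\Pi a\Pi\bar a\big),\qquad R_-=-[b_-,\Pi]-\sigma\Pi_-a\Pi\bar a.
\]
By~\eqref{eq:comm} and~\eqref{eq:comm-y}, for all $j$ and $m$,
\begin{equation}\label{eq:R}
|R_\pm f|_j\le C_{j,m}\|f\|_{X^m}.
\end{equation}

We need some test functions. Let $\chi\in C_c^\infty(\R)$ be real with $\int\chi=1$, and let $h$ be real with $h'-y/2t\in C_b^\infty$. For fixed $\e$, the function $\Phi_R=\chi(y-R)e^{-ih/\e}$ is the product of $e^{-iRy/2t\e}$ and of a function which is bounded in every $H^j$, uniformly in $R$. Therefore
\begin{equation}\label{eq:chirp}
\|\Phi_R\|_{H^{-1}}+\|\Pi_\pm\Phi_R\|_{H^2}\longrightarrow0\qquad\text{as }R\to\pm\infty.
\end{equation}

\begin{prop}[Differential equations]\label{prop:ode}
Let $\psi$ be an eigenfunction, and set $s_\pm=R_\pm\psi$. For all $j\ge0$ and $m\ge1$,
\begin{equation}\label{eq:weak}
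\|\psi\|_{X^{m+1}}+|s_\pm|_j\le C_{j,m}\|\psi\|_{H^{-m}},\qquad \|\psi\|_{H^{-1}}\le C\|\jy^{-1}\psi\|_{L^2}.
\end{equation}
Moreover $(\e D+b_\pm)\psi_\pm=s_\pm$, and
\begin{equation}\label{eq:duhamel}
\psi_\pm(y)=\frac i\e e^{-ih_\pm(y)/\e}\int_{\pm\infty}^ye^{ih_\pm/\e}s_\pm.
\end{equation}
\end{prop}

\begin{proof}
Equation~\eqref{eq:eig} bounds $y\psi$ in $H^{-m-1}$ by $\|\psi\|_{H^{-m}}$. With~\eqref{eq:R}, this gives the first estimate. For the second one, we write
\[
\psi=\frac{i\Lambda\psi-\e D\psi}{b_-+i\Lambda}-\frac{\sigma a\Pi(\bar a\psi)}{b_-+i\Lambda}.
\]
For a large fixed $\Lambda$, the last term has $H^{-1}$ norm at most $\frac12\|\psi\|_{H^{-1}}$. The $H^{-1}$ norm of the other term is at most $C\|\jy^{-1}\psi\|_{L^2}$.

Applying $\Pi_\pm$ to~\eqref{eq:eig} gives the differential equations, which read
\begin{equation}\label{eq:factor}
\e D\big(e^{ih_\pm/\e}\psi_\pm\big)=e^{ih_\pm/\e}s_\pm.
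\end{equation}
By Lemma~\ref{lem:nonstat}, the integral of the right-hand side converges at both ends of the line, so $e^{ih_\pm/\e}\psi_\pm$ has limits there. Its limit at $\pm\infty$ equals that of $\langle\psi,\Pi_\pm\Phi_R\rangle$ with $h=h_\pm$, which is zero by~\eqref{eq:chirp}. This proves~\eqref{eq:duhamel}.
\end{proof}

By~\eqref{eq:duhamel} and Lemma~\ref{lem:nonstat}, the function $\psi$ is smooth and bounded, and there are constants $\alpha=\alpha(\psi)$ and $\tilde\alpha$ such that
\begin{equation}\label{eq:tails}
\psi=\alpha e^{-ih_-/\e}+O(1/y)\ \text{ at }+\infty,\qquad \psi=\tilde\alpha e^{-ih_+/\e}+O(1/|y|)\ \text{ at }-\infty.
\end{equation}
For $|y|\ge C$, the remainders are at most $C_m\|\psi\|_{H^{-m}}/|y|$.

\subsection{Proof of the representation formula}

Let $L(t)$ and $U(t,s)$ be the Lax operator and the propagator of Proposition~\ref{prop:U}. Set $\phi=U(0,t)\delta_x\in H^{-1}$. By~\eqref{eq:U1}, the operator $U(0,t)$ is continuous from $X^1$ to $X^2$. Approximating $\delta_x$ in $X^1$ by elements of $\Sigma$, we obtain from~\eqref{eq:U1} and~\eqref{eq:U2}
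\[
(y+2tL(0)-x)\phi=0,\qquad \langle\phi,u_0^\e\rangle=\overline{u^\e(t,x)}.
\]
Since $e^{-iS/\e}(y+2tL(0)-x)e^{iS/\e}=2t\Lc_\e$, the function $\psi=e^{-iS/\e}\phi$ is an eigenfunction, and $\int\bar a\psi=\overline{u^\e(t,x)}$.

To compute $\alpha(\psi)$, we take $\Phi_R$ with $h=(y-x)^2/4t$. Then
\[
\alpha(\psi)=\lim_{R\to+\infty}\langle\phi,\Phi_R\rangle=\lim_{R\to+\infty}\overline{(U(t,0)\Phi_R)(x)}.
\]
Writing $u=u^\e(s)$, Duhamel's formula gives
\[
U(t,0)\Phi_R-e^{-i\e tD^2}\Phi_R=-2i\sigma\int_0^tU(t,s)\,uD\Pi\big(\bar u\,e^{-i\e sD^2}\Phi_R\big)\dd s.
\]
By~\eqref{eq:comm}, the $H^1$ norm of the right-hand side is at most $C_\e(\|\Pi\Phi_R\|_{H^2}+\|\Phi_R\|_{H^{-1}})$, which tends to zero. Finally, the free Schr\"odinger kernel gives $(e^{-i\e tD^2}\Phi_R)(x)=e^{-i\pi/4}(4\pi\e t)^{-1/2}$ for every $R$. This proves Theorem~\ref{thm:rep}.

\section{The Evans matrix}\label{sec:evans}

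In this section $(t,x)$ lies in a compact set $K$ of regular points. The stationary points are locally smooth functions of $(t,x)$, and $a$ does not vanish at these points. All the estimates are uniform on $K$. We identify a polynomial $P=\sum_{l=0}^{N-1}p_ly^l$ with the vector $\p\in\C^N$ of its coefficients. By~\eqref{eq:q}, $|q|^2=b_+W_-/(b_-W_+)$, so we may define the smooth nonvanishing function
\begin{equation}\label{eq:omega}
\omega=\frac{b_+}{W_+q}=\frac{b_-\bar q}{W_-}.
\end{equation}

\begin{thm}[Evans system]\label{thm:evans}
For $\e$ small and every eigenfunction $\psi$, there is a polynomial $P$ of degree at most $N-1$ such that
\begin{align}
s_\pm&=\pm\omega P/\bar a+O(\e|\p|)\quad\text{at the zeroes of }b_\pm,\label{eq:ev1}\\
\int_\R\bar a\psi&=-2i\pi p_{N-1}+O(\e|\p|),\label{eq:ev2}\\
A\p&=i\sqrt{\frac{\e}{2\pi}}\,\alpha(\psi)\,e_N+O(\e|\p|),\label{eq:ev3}
\end{align}
where $e_N$ is the last vector of the canonical basis.
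\end{thm}

\subsection{Wiener-Hopf factorization}

We first solve the equation with $\e=0$. For $\deg P\le N-1$, we set
\[
g_+^P=\frac{P}{q\,W_+(y+i0)},\qquad g_-^P=-\frac{P\bar q}{W_-(y-i0)},\qquad \psi^P=\sigma a\,\frac{ig_-^P-g_+^P}{b_-+ib_+}.
\]
Multiplication by $e^{\pm\Pi\ell}$ or $(y+i)^{-1}$ preserves $\Pi_+H^{-m}$, and multiplication by their conjugates preserves $\Pi_-H^{-m}$. A partial fraction decomposition thus shows that $g_\pm^P\in\Pi_\pm H^{-1}$. Since $b_+$ and $b_-$ have no common zero, $\jy/(b_-+ib_+)\in C_b^\infty$. Hence $\|\psi^P\|_{X^1}\le C|\p|$.

\begin{lem}[Solutions without dispersion]\label{lem:psiP}
We have $\Lc_0\psi^P=0$ and $\int\bar a\psi^P=-2i\pi p_{N-1}$. Moreover, $R_\pm\psi^P=\pm\omega P/\bar a$ at the zeroes of $b_\pm$.
\end{lem}

\begin{proof}
By~\eqref{eq:omega}, $b_\pm g_\pm^P=\pm\omega P$, so $b_+g_+^P+b_-g_-^P=0$. Using also $\sigma|a|^2=b_+-b_-$, we find
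\[
b_-\psi^P=-\sigma ag_+^P,\qquad \bar a\psi^P=g_+^P+g_-^P.
\]
Therefore $\Lc_0\psi^P=0$. By~\eqref{eq:comm-y}, $yg_+^P-\frac i{2\pi}\int\bar a\psi^P$ belongs to $H^{-1}$. Since $yg_+^P\to p_{N-1}$ at infinity, this gives the value of the integral.

Let $\gamma$ be a zero of $b_+$, and let $c=(P/(\bar aqW_+'))(\gamma)$. Then $\psi^P-c(y-\gamma+i0)^{-1}$ is smooth near $\gamma$. By~\eqref{eq:comm}, so is its projection $\Pi\psi^P-c(y-\gamma+i0)^{-1}$. Hence $R_+\psi^P=b_+\Pi\psi^P$ takes the value $cb_+'(\gamma)=(\omega P/\bar a)(\gamma)$ at $\gamma$. At a zero $\gamma$ of $b_-$, the same argument applies with $\Pi_-$, $(y-\gamma-i0)^{-1}$ and $c=-(P\bar q/(\bar aW_-'))(\gamma)$.
\end{proof}

\begin{lem}[Finite dimensional approximation]\label{lem:WH}
Let $k=4N+1$. For every eigenfunction $\psi$, there is a polynomial $P$ of degree at most $N-1$ such that for all $m\ge1$,
\begin{equation}\label{eq:WH}
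\|\psi-\psi^P\|_{X^{m+k}}\le C_m\,\e\|\psi\|_{H^{-m}}.
\end{equation}
\end{lem}

\begin{proof}
Multiplying~\eqref{eq:eig} by $\bar a$ gives $b_+g_++b_-g_-=-\e\bar aD\psi$. We divide by $\omega$:
\[
W_+q\,g_++\frac{W_-}{\bar q}g_-=(y+i)^{N-1}E,\qquad E=-\frac{\e\bar aD\psi}{(y+i)^{N-1}\omega}.
\]
The inverse of $(y+i)^{N-1}\omega$ is in $C_b^\infty$, so $\|E\|_{H^{-m-1}}\le C_m\e\|\psi\|_{H^{-m}}$. Define
\[
P:=W_+q\,g_+-(y+i)^{N-1}\Pi_+E=-\frac{W_-}{\bar q}g_-+(y+i)^{N-1}\Pi_-E.
\]
The Fourier transform of this tempered distribution is supported both in $[0,\infty)$ and in $(-\infty,0]$, so $P$ is a polynomial. Its degree is at most $N-1$ because $P\in\jy^NH^{-2}$. The definition of $P$ can be rewritten as
\[
\frac{W_+}{(y+i)^{n_+}}(g_+-g_+^P)=\frac{(y+i)^{N-1}}{(y+i)^{n_+}q}\Pi_+E,\qquad
\frac{W_-}{(y-i)^{n_-}}(g_--g_-^P)=\frac{(y+i)^{N-1}\bar q}{(y-i)^{n_-}}\Pi_-E.
\]
The coefficients on the right-hand sides belong to $C_b^\infty$. We apply Lemma~\ref{lem:div} once for each of the $n_\pm\le2N$ zeroes of $W_\pm$, and get
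\[
\|g_\pm-g_\pm^P\|_{H^{-m-k}}\le C_m\e\|\psi\|_{H^{-m}}.
\]
Finally, equation~\eqref{eq:eig} gives $b_-\psi=-\sigma ag_+-\e D\psi$ and $b_+\psi=\sigma ag_--\e D\psi$. Hence
\[
\psi=\frac{\sigma a(ig_--g_+)-(1+i)\e D\psi}{b_-+ib_+},
\]
and~\eqref{eq:WH} follows by comparison with the definition of $\psi^P$.
\end{proof}

\subsection{Oscillatory integrals on the bands}

We now prove Theorem~\ref{thm:evans}, with the polynomial $P$ of Lemma~\ref{lem:WH}.

\paragraph{Estimate of the sources}
The stationary points are nondegenerate. By van der Corput's lemma and Lemma~\ref{lem:nonstat}, formula~\eqref{eq:duhamel} gives $\|\psi_\pm\|_{L^\infty}\le C\e^{-1/2}|s_\pm|_2$. With~\eqref{eq:weak}, we deduce
\[
\|\psi\|_{H^{-1}}\le C\e^{-1/2}\|\psi\|_{H^{-1-k}}.
\]
Estimate~\eqref{eq:WH} with $m=1$ then yields
\[
\|\psi\|_{H^{-1-k}}\le C|\p|+C\sqrt\e\,\|\psi\|_{H^{-1-k}}.
\]
For $\e$ small we obtain $\|\psi\|_{H^{-1-k}}\le C|\p|$, and therefore $|s_\pm|_j\le C_j|\p|$ for all $j$. We now use~\eqref{eq:WH} with $m=1+k$:
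\[
\|\psi-\psi^P\|_{X^{1+2k}}\le C\e|\p|.
\]
In view of~\eqref{eq:R} and Lemma~\ref{lem:psiP}, this proves~\eqref{eq:ev1} and~\eqref{eq:ev2}.

\paragraph{The frequency constraint}
Let $I$ be a bounded band, that is, a bounded component of $\{\pm b_\pm<0\}$. Choose a real $\chi\in C_c^\infty$, equal to $1$ near $\bar I$, whose support contains no other zero of $b_\pm$ and such that $\pm b_\pm>0$ on the support of $\chi'$. By~\eqref{eq:factor},
\[
\int_\R\chi e^{ih_\pm/\e}s_\pm=i\e\big\langle\psi,\Pi_\pm(\chi'e^{-ih_\pm/\e})\big\rangle.
\]
For $\pm\xi\ge0$, the derivative of the phase $h_\pm/\e+y\xi$ has modulus at least $(\e^{-1}+|\xi|)/C$ on the support of $\chi'$. Integrating by parts in the Fourier transform, we see that $\Pi_\pm(\chi'e^{-ih_\pm/\e})=O(\e)$ in every $H^j$. Thus
\begin{equation}\label{eq:band}
\int_\R\chi e^{ih_\pm/\e}s_\pm=O(\e^2|\p|).
\end{equation}
For the band $(y_N,+\infty)$, we take $\chi$ equal to $1$ near $[y_N,+\infty)$, with the same conditions on the left of $y_N$. There is now a boundary term at $+\infty$, and we get
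\begin{equation}\label{eq:lead}
\int_\R\chi e^{ih_-/\e}s_-=-i\e\alpha(\psi)+O(\e^2|\p|).
\end{equation}

\paragraph{Stationary phase}
By~\eqref{eq:omega}, we have $|\omega|^2=b_+b_-/W$ and $\arg\omega=-\arg q$. At a zero of $b_\pm$, we have $|b_\mp|=|a|^2$, so that
\[
\frac{\omega}{\bar a}=\sqrt{\frac{|b_\pm'|}{|W'|}}\,e^{i(\arg a-\arg q)}.
\]
The stationary phase formula and~\eqref{eq:ev1} therefore give
\[
\int_\R\chi e^{ih_\pm/\e}s_\pm=\pm\sqrt{2\pi\e}\sum_{y\in\partial I}\kappa(y)P(y)+O(\e^{3/2}|\p|).
\]
For the unbounded band, the sum has one term, and a neighborhood of $+\infty$ contributes $O(\e^2|\p|)$ after two integrations by parts. Comparing with~\eqref{eq:band} and~\eqref{eq:lead}, we obtain the $N$ rows of~\eqref{eq:ev3}. This ends the proof of Theorem~\ref{thm:evans}.

\subsection{Lower bounds for the Evans function}

\begin{lem}[Nondegeneracy]\label{lem:nondeg}
If $\sigma=1$ or $\min(n_+,n_-)=1$, then $|\det A|\ge1/C$. If $\sigma=1$, then at every regular point, $|\uapp|^2\le\sup v_+-\inf v_-$.
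\end{lem}

\begin{proof}
We let the $2N$ phases $\Theta(y)$ take arbitrary real values. Let $\p$ be annihilated by the first $N-1$ rows of $A$, and set $\mu=|P|^2/|W'|$ at the stationary points. Then $\mu(y_j')=\mu(y_j'')=:\mu_j$.

At a stationary point, $W'$ has the sign of $(b_+b_-)'$. This sign is $\sigma$ at the left endpoint of a band, and $-\sigma$ at a right endpoint. For a function $F$ on the stationary points, we thus have
\begin{equation}\label{eq:res}
\sigma\sum_{W(y)=0}\frac{F|P|^2}{W'}(y)=(F\mu)(y_N)-(F\mu)(y_0)+\sum_{j=1}^{N-1}\mu_j\big(F(y_j')-F(y_j'')\big).
\end{equation}
We regard $|P|^2$ as a polynomial of degree at most $2N-2$. For $F=1$, the left-hand side is zero by the residue theorem, so $\mu(y_0)=\mu(y_N)$.

Assume that $A\p=0$. Then $P(y_N)=0$, hence $P(y_0)=0$. One of the points $y_0,y_N$, which we call $y_*$, lies in no bounded band. Indeed, we can take $y_*=y_N$ if $n_+=1$, and $y_*=y_0$ if $n_-=1$. If $\sigma=1$, we take $y_*=y_N$, since $b_+(y_N)>0$. Let $F=1/(y-y_*)$. As $|P|^2$ has a double zero at $y_*$, the function $F|P|^2$ is a polynomial vanishing at $y_*$, and the left-hand side of~\eqref{eq:res} is zero again. Since $F(y_j')>F(y_j'')$ for all $j$, every $\mu_j$ vanishes. Thus $P$ has $2N$ zeroes, and $P=0$. We have shown that $\det A\ne0$ for all values of the phases, and the lower bound follows by compactness.

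Finally, let $\sigma=1$ and $\p=A^{-1}e_N$, so that $\mu(y_N)=1$ and $p_{N-1}=\det A'/\det A$. With $F=y$, identity~\eqref{eq:res} becomes
\[
2t|\uapp|^2=|p_{N-1}|^2=y_N-y_0-\sum_j\mu_j(y_j''-y_j').
\]
We conclude by noting that $y_N-y_0=2t(v_+(y_0)-v_-(y_N))$.
\end{proof}

In the remaining case, the determinant is small only on a small set.

\begin{lem}[Small values]\label{lem:small}
Fix $t>0$, and let $J$ be a compact interval such that $\{t\}\times J$ consists of regular points. Then
\[
\lim_{\delta\to0}\limsup_{\e\to0}\Leb\{x\in J\mid|\det A(t,x;\e)|\le\delta\}=0.
\]
\end{lem}

\begin{proof}
Along a stationary point $y=y(x)$, we have $\frac{\mathrm d}{\mathrm dx}h_\pm(y)=(x-y)/2t$. Set $k_j=(y_j''-y_j')/2t\in[1/C,C]$. We expand $\det A$ by multilinearity into Vandermonde determinants. Uniformly for $x\in J$ and $\tau\in[0,1]$, this gives
\[
|\det A(t,x+\e\tau;\e)|=|\Delta(\tau)|+O(\e),\qquad \Delta(\tau)=\sum_{G\subset\{1,\dots,N-1\}}c_G\prod_{j\in G}e^{-ik_j\tau}.
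\]
Here $c_G$ depends on $(x,\e)$, and $1/C\le|c_G|\le C$. Only $G=\emptyset$ has frequency zero, so the functions $\Delta$ of this form are a compact family of nonzero entire functions. By compactness, the measure of $\{\tau\in[0,1]\mid|\Delta(\tau)|\le2\delta\}$ tends to zero with $\delta$, uniformly in the family. It remains to cover $J$ by intervals of length $\e$.
\end{proof}

\section{Zero-dispersion limit}\label{sec:zero}

\subsection{Pointwise asymptotics}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Theorem~\ref{thm:evans} to the eigenfunction of Theorem~\ref{thm:rep}. This gives
\begin{equation}\label{eq:system}
A\p=\frac{ie^{i\pi/4}}{2\pi\sqrt{2t}}\,e_N+O(\e|\p|),\qquad \overline{u^\e(t,x)}=-2i\pi p_{N-1}+O(\e|\p|).
\end{equation}
The coefficients of $A$ are bounded, so $\|A^{-1}\|\le C/|\det A|$. If $|\det A|/\e$ is large enough, the first remainder can be absorbed, and $|\p|\le C/|\det A|$. Cramer's rule then gives
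\[
\overline{u^\e(t,x)}=\frac{e^{i\pi/4}}{\sqrt{2t}}\frac{\det A'}{\det A}+O\big(\e|\det A|^{-2}\big).
\]
This is point 1. Point 2 follows from Lemma~\ref{lem:nondeg}.
\end{proof}

\subsection{Limit of the density}

We now use the same operator with $x$ replaced by a complex number. For $\e=0$, its inversion is a classical Wiener-Hopf computation for singular integral operators, in the spirit of~\cite{KP}.

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $z\in\C$ with $\eta=\Im z>0$, and define $b_\pm$ and $\Lc_\e$ with $z$ in place of $x$. Set
\[
f^\e=e^{-iS/\e}\,U(0,t)\frac{u^\e(t)}{y-z}\in H^\infty,\qquad\text{so that}\qquad\|f^\e\|_{L^2}^2=\int_\R\frac{|u^\e(t,x)|^2}{|x-z|^2}\dd x.
\]
For $\varphi\in\Sigma$, identities~\eqref{eq:U1} and~\eqref{eq:U2} give
\[
\langle e^{iS/\e}f^\e,(y+2tL(0)-\bar z)\varphi\rangle=\langle u^\e(t),U(t,0)\varphi\rangle=\langle u_0^\e,\varphi\rangle.
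\]
This means that $\Lc_\e f^\e=a/2t$. Next, we define
\[
\ell_z(y)=\int_{v_-(y)}^{v_+(y)}\frac{2t\dd\lambda}{y+2t\lambda-z},\qquad f^0=\frac{a\,e^{-\Pi\ell_z}}{2t\,b_-}.
\]
Both functions belong to $H^\infty$, and $e^{\ell_z}=b_+/b_-$. We have $2t\sigma\bar af^0=e^{\Pi_-\ell_z}-e^{-\Pi\ell_z}$, hence $2t\sigma\Pi(\bar af^0)=1-e^{-\Pi\ell_z}$ and $\Lc_0f^0=a/2t$. It follows that $\Lc_\e(f^\e-f^0)=-\e Df^0$, and in particular $f^\e-f^0\in\Sigma$. We take the imaginary part of the scalar product with $f^\e-f^0$, and obtain
\[
\|f^\e-f^0\|_{L^2}\le\frac{2t\e}{\eta}\|Df^0\|_{L^2}.
\]

It remains to compute $\|f^0\|_{L^2}$. Let $w=\Pi_-\ell_z-\overline{\Pi\ell_z}$. Since $\Im e^{\ell_z}=\sigma\eta|a|^2/(2t|b_-|^2)$, we have $|f^0|^2=\frac{\sigma}{2t\eta}\Im e^w$. The function $e^w-1-w$ is integrable and has only nonpositive frequencies, so its integral vanishes. As $\Im w=\Im\ell_z$, we get
\[
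\|f^0\|_{L^2}^2=\sigma\int_\R\int_{v_-(y)}^{v_+(y)}\frac{\dd\lambda\dd y}{|y+2t\lambda-z|^2}=\int_\R\frac{\varrho(x)}{|x-z|^2}\dd x,
\]
where $\varrho$ is the limit announced in point 1. The Poisson integrals of the positive measures $|u^\e(t)|^2\dd x$ thus converge to that of $\varrho\dd x$ at every point of the upper half-plane. This proves point 1.

The values of $x$ for which $(t,x)$ is not regular are the critical values of the maps $y\mapsto y+2tv_\pm(y)$ and the images of the zeroes of $a$ under these maps. They form a closed set $Z$. If $a\ne0$ almost everywhere, then $Z$ has measure zero, by Sard's theorem. Convergence in measure follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:small}.

Let $\sigma=1$, let $J$ be a compact interval and let $\delta>0$. Choose $\chi\in C_c(\R;[0,1])$ equal to $1$ near $Z\cap J$, with $\int\chi\le\delta$. On $J\cap\operatorname{supp}(1-\chi)$, the convergence is uniform. Since $\varrho$ and $\uapp$ are bounded (Lemma~\ref{lem:nondeg}), point 1 gives $\limsup\int\chi|u^\e-\uapp|^2\le C\delta$. This proves the convergence in $L^2(J)$.
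\end{proof}

\section{Lifespan in the focusing case}\label{sec:life}

We show that blow-up produces a square integrable eigenfunction, and we exclude such eigenfunctions under the assumptions of Theorem~\ref{thm:life}. Then we use a zero of the Evans function to force blow-up.

\subsection{Bound states}

\begin{lem}[Bound states]\label{lem:bound}
Let $\psi$ be an eigenfunction with $\alpha(\psi)=0$. Then $\psi\in\Sigma$, the integrals in~\eqref{eq:duhamel} may start from either end of the line, and
\begin{equation}\label{eq:halfD}
\e|D|\big(|\psi|^2\big)=-2\sigma\Re(g_+\overline{g_-}).
\end{equation}
If moreover $t<T^\e$, then $\psi=0$.
\end{lem}

\begin{proof}
Since $\alpha(\psi)=0$, the integral for $\psi_-$ may start from either end, and Lemma~\ref{lem:nonstat} gives $\psi_-\in H^\infty$. Thus $g_-=\bar a\psi_-+[\Pi_-,\bar a]\psi\in H^\infty$. Equation~\eqref{eq:eig} implies
\begin{equation}\label{eq:flux}
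\e\partial_y|\psi|^2=2\sigma\Im(g_+\overline{g_-}).
\end{equation}
We integrate against $\chi(y/R)$, with $\chi\in C_c^\infty$ equal to $1$ near $0$, and let $R\to\infty$. By~\eqref{eq:tails}, we get $-\e|\tilde\alpha|^2=2\sigma\Im\langle g_+,g_-\rangle=0$. Hence the integral for $\psi_+$ may also start from either end, and $\psi\in H^\infty$. Equation~\eqref{eq:eig} then gives $\psi\in\Sigma$.

The product $g_+\overline{g_-}$ has only nonnegative frequencies, so~\eqref{eq:halfD} is obtained by applying $-i\sgn(D)$ to~\eqref{eq:flux}. Finally, if $t<T^\e$, then~\eqref{eq:U1} gives $(y-x)U(t,0)(e^{iS/\e}\psi)=0$, so $\psi=0$.
\end{proof}

\begin{prop}[Blow-up produces a bound state]\label{prop:criterion}
If $T^\e<\infty$, there exist $x\in\R$ and a nonzero eigenfunction $\psi$ at $(T^\e,x)$ with $\alpha(\psi)=0$.
\end{prop}

\begin{proof}
Here $\e$ is fixed. By Appendix~\ref{app:lax}, there are $t_n\to T^\e$ and $x_n$ such that $|u^\e(t_n,x_n)|\to\infty$. If $\K=\T$, we take $x_n\in[0,2\pi]$. We translate by $x_n$, so that $x=0$ and the coefficients are $a(\cdot+x_n)$ and $S'(\cdot+x_n)$. Along a subsequence, these coefficients converge locally uniformly with all their derivatives.

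By~\eqref{eq:weak}, the eigenfunctions given by Theorem~\ref{thm:rep} tend to infinity in $H^{-1}$. Normalizing them, we obtain eigenfunctions $\psi_n$ with $\|\psi_n\|_{H^{-1}}=1$ and $\alpha(\psi_n)\to0$. They are bounded in $X^2$, which embeds compactly in $H^{-3}$. Let $\psi\in H^{-1}$ be a limit point in $H^{-3}$. It is an eigenfunction for the limit coefficients. It is nonzero, because~\eqref{eq:weak} and~\eqref{eq:duhamel} give
\[
1\le C\|\psi_n\|_{L^\infty}\le C_\e\|\psi_n\|_{H^{-3}}.
\]
Moreover $\alpha(\psi)=0$, by the uniform bound on the remainder in~\eqref{eq:tails}.

If $|x_n|\to\infty$ along a subsequence, then $\K=\R$ and the limit of $a(\cdot+x_n)$ is zero. Then $|\psi|$ is constant, which contradicts $\psi\neq0$ and $\alpha(\psi)=0$. Hence we may assume that $x_n\to x$, and we translate back.
\end{proof}

\begin{rk}\label{rk:global}
For an eigenfunction $\psi\in\Sigma$, the identity $\Im\langle\Lc_\e\psi,y\psi\rangle=0$ and~\eqref{eq:comm-y} give $\e\|\psi\|_{L^2}^2+\frac\sigma{2\pi}|\int\bar a\psi|^2=0$. We recover the known fact that $T^\e=+\infty$ when $\sigma=1$, see~\cite{CFL1,CFL2}.
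\end{rk}

\subsection{Existence beyond the breaking time}

\begin{proof}[Proof of point 1 in Theorem~\ref{thm:life}]
We argue by contradiction. By Proposition~\ref{prop:criterion}, there is a sequence $\e\to0$, with nonzero eigenfunctions $\psi\in\Sigma$ at points $(t,x)$ such that $t\le T$. We omit the index of the sequence. By assumption, $b_-'\ge\frac1{2T}+\inf S''>0$.

$\bullet$ We first show that $(t,x)$ stays in a compact subset of $(0,T]\times\R$. The identity $\Re\langle\Lc_\e\psi,\psi'\rangle=0$ gives
\[
\int_\R b_-'|\psi|^2\le2\|a\psi\|_{L^2}\|a'\psi\|_{L^2}.
\]
Since $b_-'=\frac1{2t}+S''$, the time $t$ is bounded from below. We also get $\|\psi\|_{L^2}\le C\|a\psi\|_{L^2}$. On the torus we may assume that $x\in[0,2\pi]$. On the line, \eqref{eq:tails} gives $|\psi(y)|\le C\|\psi\|_{L^2}/|y-x|$ for $|y-x|\ge C$. As $a$ tends to zero at infinity, $|x|\to\infty$ would imply $\|a\psi\|_{L^2}=o(\|\psi\|_{L^2})$. Hence $x$ is bounded.

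$\bullet$ Let $\beta$ be the only zero of $b_-$, and let $M=\|\psi\|_{H^{-3}}$. We estimate $\psi$ near $\beta$. Since $a$ does not vanish, we have $|a(\beta)|\ge1/C$. There is thus $\delta>0$ such that $b_+=b_--|a|^2\le-\delta\jy$ on $(-\infty,\beta+\delta]$. We start the integral for $\psi_+$ from $-\infty$. By Lemma~\ref{lem:nonstat} and~\eqref{eq:weak}, the $C^2$ norm of $\psi_+$ on this half-line is at most $CM$.

For $\psi_-$, we differentiate $(\e D+b_-)\psi_-=s_-$ exactly $j+1$ times, and take the real part of the scalar product with $\psi_-^{(j)}$. The term containing $\e$ disappears, and we get
\[
\Big(j+\frac12\Big)\int_\R b_-'|\psi_-^{(j)}|^2\le\Big(\|s_-^{(j+1)}\|_{L^2}+C_j\sum_{l<j}\|\psi_-^{(l)}\|_{L^2}\Big)\|\psi_-^{(j)}\|_{L^2}.
\]
By induction, $\|\psi_-\|_{H^3}\le CM$. Using~\eqref{eq:comm} for $g_-$, we conclude that
\begin{equation}\label{eq:local}
\|\psi\|_{C^2([\beta-\delta,\beta+\delta])}+\|g_-\|_{L^\infty}\le CM.
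\end{equation}

$\bullet$ At the point $\beta$, equation~\eqref{eq:eig} reads $g_+(\beta)=\e D\psi(\beta)/a(\beta)$. The factor $\e$ therefore cancels in~\eqref{eq:halfD}, and
\[
\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{|\psi(\beta)|^2-|\psi(y)|^2}{(y-\beta)^2}\dd y=|D|\big(|\psi|^2\big)(\beta)=O(M^2).
\]
By~\eqref{eq:local}, this bounds the integral of $|\psi|^2/(y-\beta)^2$ over $|y-\beta|\ge\delta$ by $CM^2$. With~\eqref{eq:weak}, we arrive at
\[
\|\psi\|_{H^{-1}}\le C\|\jy^{-1}\psi\|_{L^2}\le C'\|\psi\|_{H^{-3}},
\]
with constants independent of $\e$.

$\bullet$ We normalize $M=1$. The sequence is then bounded in $X^2$, hence relatively compact in $H^{-3}$. A limit point is a nonzero solution $\psi\in H^{-1}\cap\jy L^2$ of $\Lc_0\psi=0$, that is, of $b_-\psi=ag_+$. By~\eqref{eq:comm} we have $g_+\in\jy L^2$, so this equation implies $\psi\in L^2$.

We conclude by the argument of Coburn's lemma~\cite{Cob}. The identity $b_-|\psi|^2=|g_+|^2+g_+\overline{g_-}$ shows that $g_+\overline{g_-}$ is real. This function is integrable and has only nonnegative frequencies, so it is zero. A nonzero element of $\Pi_\pm L^2$ is nonzero almost everywhere, hence $g_+=0$ or $g_-=0$. In the second case, the relation $b_+g_++b_-g_-=0$ shows that $g_+$ vanishes near infinity, so $g_+=0$ again. Therefore $b_-\psi=0$ and $\psi=0$, which is a contradiction.
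\end{proof}

\subsection{An example of blow-up}

\begin{proof}[Proof of point 2 in Theorem~\ref{thm:life}]
Let $a$ be an even positive Schwartz function such that $a^2\le12$, with equality on $[-4,4]$. Let $w\in C_b^\infty$ be real and odd, with $w=y^3-8y$ on $[-4,4]$ and $w\ge7$ on $[4,\infty)$. We take $S'=w+a^2/2$, and we work at $x=0$. Then $b_+(y)=-b_-(-y)$. The function $b_-$ has no zero outside $[-4,4]$, and on this interval
\[
b_-(y)=y^3-\Big(8-\frac1{2t}\Big)y+6.
\]

$\bullet$ Define $t_c$ by $8-\frac1{2t_c}=3^{5/3}$. For $t\in(t_c,\frac12]$, the function $b_-$ has three simple zeroes $\beta_1<0<\beta_2<\beta_3$, whose sum is zero. They equal $-3,1,2$ at $t=\frac12$, and $\beta_2,\beta_3$ merge at $t=t_c$. The point $(t,0)$ is regular, with $N=3$ and $W=\prod_j(y^2-\beta_j^2)$. We have $y_3=\beta_3$, and we take $(\beta_1,\beta_2)$ as the first band. Writing $\kappa_j=\kappa(\beta_j)$, we compute
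\[
\Big|\frac{\kappa_2}{\kappa_1}\Big|^2=\frac{\beta_2+2\beta_3}{\beta_3-\beta_2}>2,\qquad
r(t):=\Big|\frac{\kappa_1\beta_1}{\kappa_2\beta_2}\Big|=\frac{|\kappa_2|(\beta_3^2-\beta_2^2)}{|\kappa_1|(\beta_1^2-\beta_3^2)}.
\]
Thus $r(\frac12)^2=9/5$, and $r(t)\to0$ as $t\to t_c$. We fix $t_1\in(t_c,\frac12)$ with $r(t_1)<1$. The phase
\[
\theta=\Theta(\beta_2)-\Theta(\beta_1)=\frac1\e\int_{\beta_1}^{\beta_2}b_-+\vartheta(t)
\]
involves a positive integral and a continuous function $\vartheta$. For a large integer $n$, the equation $\theta=2\pi n+\tau$ defines $\e=O(1/n)$ as a continuous function of $(t,\tau)$ on the rectangle $\mathcal R=[t_1,\frac12]\times[-\pi,\pi]$. Assume that $T^\e>\frac12$ for all these values of $\e$. It is enough to reach a contradiction for every large $n$.

$\bullet$ Let $\psi$ be the eigenfunction of Theorem~\ref{thm:rep}. By Lemma~\ref{lem:bound}, it spans the space of eigenfunctions. The reflection $y\mapsto-y$ conjugates $\Lc_\e$ to $-\Lc_\e$, so $\psi(-y)=\nu\psi(y)$ with $\nu=\pm1$. It follows that $s_-(y)=-\nu s_+(-y)$. Moreover $d=0$ and $\ell$ is odd, so $q(-y)=1/\overline{q(y)}$ and $\omega$ is even. By~\eqref{eq:ev1}, the polynomial $P(y)-\nu P(-y)$ is $O(\e|\p|)$ at the three points $\beta_j$. Its coefficients are therefore $O(\e|\p|)$. Note that $\p\ne0$ by~\eqref{eq:system}.

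If $\nu=-1$, then $u^\e(t,0)=0$ because $a$ is even. In addition, the first row of~\eqref{eq:system} gives $\kappa_1\beta_1+\kappa_2\beta_2=O(\e)$. This is impossible at $t=\frac12$, where $r\ne1$.

If $\nu=1$, the first row of~\eqref{eq:system} gives
\[
(\kappa_1+\kappa_2)p_0+(\kappa_1\beta_1^2+\kappa_2\beta_2^2)p_2=O(\e|\p|).
\]
Since $|\kappa_1+\kappa_2|\ge1/C$, we get $|\p|\le C|p_2|$. We insert the value of $p_0$ in the last row and divide by $p_2$. Using the second relation in~\eqref{eq:system}, we obtain
\begin{equation}\label{eq:winding}
\frac{e^{i\pi/4}(\kappa_1+\kappa_2)}{\sqrt{2t}\,\kappa_1\kappa_3(\beta_3^2-\beta_1^2)\,\overline{u^\e(t,0)}}=1-r(t)e^{i\tau}+O(\e).
\end{equation}
In particular, $|u^\e(t,0)|\ge1/C$ in this case.

$\bullet$ By scaling and continuity of the flow, $u^\e(t,0)$ is continuous on $\mathcal R$. It is either zero or of modulus at least $1/C$, and the second case occurs at $t=\frac12$. Hence $\nu=1$ on all of $\mathcal R$. The left-hand side of~\eqref{eq:winding} is then continuous and does not vanish on $\mathcal R$, so its winding number along $\partial\mathcal R$ is zero. On the other hand, since $r(t_1)<1<r(\frac12)$, the function $1-r(t)e^{i\tau}$ does not vanish on $\partial\mathcal R$ and has winding number $\pm1$. This contradicts~\eqref{eq:winding} for large $n$.
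\end{proof}

\appendix
\section{Appendices}

\subsection{Cauchy problem and Lax pair}\label{app:lax}

The substitution $u(t)=\sqrt\e\,\tilde u(\e t)$ reduces~\eqref{eq:cm} to the case $\e=1$. We use the following result, from~\cite{dMP} and~\cite[Theorem~1.1]{CFL1} on $\R$, and from~\cite[Theorem~1.1]{CFL2} on $\T$. For every integer $m\ge1$ and all data in $H^m(\K)$, there is a unique local solution in $H^m(\K)$. Its time of existence is bounded from below in terms of the norm of the data, and it depends continuously on the data.

Along a solution $u$, we set
\[
L=\e D+\sigma u\Pi\bar u,\qquad B=\e D^2+2\sigma uD\Pi\bar u,
\]
so that $i\partial_tu=Bu$. We recall the verification of the Lax equation, since we use it on $L^2(\R)$ also when $u$ is periodic. Let $V=D\Pi(|u|^2)$. Then $D|u|^2=V-\bar V$, $\Pi V\Pi=V\Pi$ and $\Pi\bar V\Pi=\Pi\bar V$. The Leibniz rule gives
\begin{align*}
[D^2,u\Pi\bar u]+2[uD\Pi\bar u,D]&=(D^2u)\Pi\bar u-u\Pi(D^2\bar u),\\
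[uD\Pi\bar u,u\Pi\bar u]=u\Pi(D|u|^2)\Pi\bar u&=uV\Pi\bar u-u\Pi\bar V\bar u.
\end{align*}
Therefore $[B,L]=\sigma\big((Bu)\Pi\bar u-u\Pi\overline{Bu}\big)$, that is,
\begin{equation}\label{eq:laxeq}
i\partial_tL=[B,L].
\end{equation}

The same computation holds on $L^2(\K)$, and gives the known conservation laws $\|L^ju\|_{L^2(\K)}$, $0\le j\le m$, see~\cite{GL,CFL1,CFL2}. We have $\e\|Du\|_{L^2}\le\|Lu\|_{L^2}+\|u\|_{L^\infty}^2\|u\|_{L^2}$. For $j\ge2$, the norm of $L^ju-(\e D)^ju$ in $L^2$ is bounded by a polynomial in $\|u\|_{H^{j-1}}$. A bound in $L^\infty$ thus controls all the Sobolev norms. Hence the lifespan does not depend on $m$, and $u^\e$ is unbounded on $[0,T^\e)\times\K$ if $T^\e<\infty$.

\begin{prop}[Propagator]\label{prop:U}
Let $u=u^\e$. For $s,t\in[0,T^\e)$, the equation $i\partial_tf=Bf$ has a propagator $U(t,s)$, which is unitary on $L^2(\R)$ and bounded on $H^m(\R)$ for all $m\in\Z$. It preserves $\Sigma$, and for $f\in\Sigma$,
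\begin{gather}
L(t)U(t,s)f=U(t,s)L(s)f,\qquad yU(t,s)f=U(t,s)\big(y+2(t-s)L(s)\big)f,\label{eq:U1}\\
\langle U(t,s)f,u(t)\rangle=\langle f,u(s)\rangle.\label{eq:U2}
\end{gather}
\end{prop}

\begin{proof}
The operator $B$ is symmetric, and $[D^m,B]$ maps $H^m$ to $L^2$. The energy method gives the propagator on $H^m$ for $m\ge0$, and duality gives it for $m<0$. The first identity follows from~\eqref{eq:laxeq}.

For $\eta\in\R$, the operator $B_\eta=e^{i\eta y}Be^{-i\eta y}$ is obtained by replacing $D$ by $D-\eta$ in the multipliers $D^2$ and $D\Pi=\max(D,0)$. Hence $(B_\eta-B)/\eta\to-2L$ as $\eta\to0$, boundedly and strongly from $H^{m+1}$ to $H^m$. Duhamel's formula reads
\[
e^{i\eta y}U(t,s)f-U(t,s)e^{i\eta y}f=-i\int_s^tU(t,\tau)(B_\eta-B)(\tau)\,e^{i\eta y}U(\tau,s)f\dd\tau.
\]
We divide by $i\eta$ and let $\eta\to0$. This gives the second identity in~\eqref{eq:U1}, and shows that $t\mapsto U(t,s)f$ is continuous with values in $\Sigma$.

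Since $[y,D\Pi]=i\Pi$, the operators $D\Pi$ and $B$ preserve $\Sigma\subset L^1$. For $F\in\Sigma$, we have $\langle D\Pi F,|u|^2\rangle=\langle F,V\rangle$. In the periodic case, this is seen by expanding $|u|^2$ in Fourier series. Thus $\langle BF,u\rangle=\langle F,Bu\rangle$, and the time derivative of the left-hand side of~\eqref{eq:U2} is zero.
\end{proof}

\subsection{Two elementary estimates}

The constants in the first lemma are uniform in the sense of part~\ref{part:ode}.

\begin{lem}[Nonstationary phase]\label{lem:nonstat}
Let $(b,h)$ be $(b_+,h_+)$ or $(b_-,h_-)$. Let $I$ be a half-line with infinite end $y_\infty\in\{-\infty,+\infty\}$, on which $|b|\ge\delta\jy$. For $s\in C_b^\infty$, the improper integral
\[
f(y)=\frac i\e e^{-ih(y)/\e}\int_{y_\infty}^ye^{ih/\e}s
\]
converges, and $|f^{(j)}(y)|\le C_{j,\delta}\|s\|_{C^{2j+2}}\jy^{-1}$ on $I$, for all $j\ge0$.
\end{lem}

\begin{proof}
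Let $n=j+2$ and $f_n=\sum_{l=0}^{n-1}(-b^{-1}\e D)^l(s/b)$. This function satisfies the announced bound. The error $\zeta=s-(\e D+b)f_n$ and its first $j$ derivatives are $O(\e^n\jy^{-n})$. Hence the integral converges, and
\[
f-f_n=\frac i\e e^{-ih/\e}\int_{y_\infty}^ye^{ih/\e}\zeta=O\big(\e^{n-1}\jy^{1-n}\big).
\]
By the equation $(\e D+b)(f-f_n)=\zeta$, each derivative of $f-f_n$ costs at most a factor $C\jy/\e$.
\end{proof}

\begin{lem}[Division in the Hardy space]\label{lem:div}
Let $\gamma$ lie in a bounded subset of $\R$, let $m\ge0$, and let $f\in\Pi_\pm H^{-1}$. Then
\[
\|f\|_{H^{-m-2}}\le C_m\Big\|\frac{y-\gamma}{y\pm i}f\Big\|_{H^{-m}}.
\]
\end{lem}

\begin{proof}
By complex conjugation, it is enough to treat the sign $+$. Set $F=f/(y+i)$ and $f_1=(y-\gamma)F$, so that $f=f_1+(\gamma+i)F$. We have $(i\partial_\xi-\gamma)\widehat F=\widehat{f_1}$, and $\widehat F=0$ for $\xi<0$. For $\xi>0$, we deduce
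\[
|\widehat F(\xi)|\le\int_0^\xi|\widehat{f_1}|\le C\langle\xi\rangle^{m+1/2}\|f_1\|_{H^{-m}}.
\]
This bounds $F$, and hence $f$, in $H^{-m-2}$.
\end{proof}

\end{document}
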